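# Critical points on the boundaries of rotation domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a boundary component of an invariant Siegel disc or Herman ring of a rational map contains a critical point if and only if the rotation number is a Herman number. Sufficiency, which covers all Diophantine numbers, holds for every holomorphic map defined near that boundary component. The main tool is a bound on the criticality of pullbacks that needs no growth of derivatives.

## 1. Introduction

Let $f$ be a holomorphic map from an open subset of $\hat{\mathbb C}$ to $\hat{\mathbb C}$. Its *Fatou set* consists of the points near which all iterates are defined and form a normal family. An invariant component $\Delta$ of the Fatou set is a *rotation domain* if $f|_\Delta$ is conformally conjugate to the rotation by an irrational angle $2\pi\alpha$ of a disc (*Siegel disc*) or of an annulus of finite modulus (*Herman ring*).

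An irrational number $\alpha$ is a *Herman number*, $\alpha\in\mathcal H$, if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to a rotation. All Diophantine numbers belong to $\mathcal H$. Yoccoz [Y] described $\mathcal H$ arithmetically; see Section 4.

**Theorem 1.1.** *Let $\Delta$ be a rotation domain of a rational map $f$ of degree at least two, with rotation number $\alpha$, and let $X$ be a component of $\partial\Delta$. Then $X$ contains a critical point of $f$ if and only if $\alpha\in\mathcal H$.*

For a periodic domain one applies this to an iterate, and the critical point lies on the boundary of some member of the cycle. One implication is purely local.

**Theorem 1.2.** *Let $\Delta$ be a rotation domain of an arbitrary holomorphic map $f$, and let $X$ be a component of $\partial\Delta$ contained in the domain of $f$.*

*(1) If $X$ contains no critical point, then $f$ is injective on $X$.*

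*(2) If $\alpha\in\mathcal H$, then $X$ contains a critical point.*

**Corollary 1.3.** *An invariant Siegel disc of a transcendental entire or meromorphic function with rotation number in $\mathcal H$ is unbounded or has a critical point on its boundary.*

Fatou showed that, for rational $f$, the critical orbits accumulate on all of $\partial\Delta$. Mañé [M] showed that recurrent critical points are responsible. Ghys [G] found a critical point on $\partial\Delta$ itself when $\alpha$ is Diophantine and $\partial\Delta$ is a Jordan curve. Herman [H] replaced the last assumption by injectivity on $\partial\Delta$, verified what was needed for $z^d+c$, and asked about the general case. Some arithmetic condition is necessary, by examples of Ghys and Herman (see [D]).

For polynomials, Rogers [R] reduced the question to excluding indecomposable boundaries. Graczyk and Świątek [GS] proved Theorem 1.2(2) for Siegel discs of bounded type, and Zhang [Z1] showed that such discs of rational maps are quasidiscs. A class of rotation numbers of full measure was treated in [PZ] for quadratic polynomials and in [Z2] for all polynomials. Chéritat and Roesch [CR] reached all of $\mathcal H$ for polynomials with two critical values; see [BF] for entire functions. The equivalence in Theorem 1.1 was proved for quadratic polynomials of high type by Shishikura and Yang [SY] and Cheraghi [C]. A renormalization theory for all neutral quadratic polynomials is developed in [DL], [DLL]. To our knowledge, for general rational maps the question was open beyond bounded type.

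Our starting point is the paper [PR] of Przytycki and Rohde. They obtain porosity of Julia sets by pulling back discs with bounded criticality. Such pullbacks come from the Collet–Eckmann condition, which rules out rotation domains. Lemma 2.1 below gives bounded criticality for any map, at any scale. It requires only that the orbit along which one pulls back returns a bounded number of times. Proposition 2.2 then continues inverse branches to discs of arbitrarily large relative size. Both halves of Theorem 1.1 rest on it.

Length–area estimates for inverse branches go back to Gross's star theorem and, in dynamics, to [L] and [BD]. There the areas of the branches of one iterate are added. Here we add areas along one orbit, as Ye [Ye] does with hyperbolic area. The passage from (1) to (2) in Theorem 1.2 is the argument of Ghys and Herman, see also [PM]. The recursion in Section 4 is modelled on [Y].

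Section 2 contains the continuation results and Section 3 the proof of Theorem 1.2. In Section 4 we treat $\alpha\notin\mathcal H$.

## 2. Continuation of inverse branches

Discs $B(z,r)$ and derivatives are euclidean. In this section $K\subset\mathbb C$ is compact, and $f$ is holomorphic, finite and nowhere locally constant near $K$. Fix a compact neighborhood $K'$ of $K$ near which the same holds, with no critical point in $K'\setminus K$.

Choose $\rho>0$ with the following property. Suppose $\operatorname{dist}(w,K)\le\rho$, and $W\ni f(w)$ is a Jordan domain of diameter at most $\rho$ with no critical value of $f|_{K'}$ on its boundary. Then the component of $f^{-1}(W)$ containing $w$ is a Jordan domain in $K'$ with at most one critical point.

**Lemma 2.1 (few returns give bounded criticality).** *For every $k$ there are $\eta>0$ and $D<\infty$ with the following property. Let $w_0,\dots,w_n$ lie within distance $\rho$ of $K$, with $f(w_{j+1})=w_j$, and let $\sigma\le\rho$. Assume that $w_j\in B(w_0,\sigma)$ for at most $k$ indices $j$, and that no iterate of $f$ maps $B(w_0,\sigma/2)$ into $B(w_0,\sigma/4)$.*

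*Then the pullback of $B(w_0,\eta\sigma)$ along $w_0,\dots,w_n$ is simply connected, and $f^n$ is proper of degree at most $D$ on it. If $K$ contains no critical point, then $D=1$.*

*Proof.* Let $\lambda=1/\sigma$ on $B(w_0,\sigma)$ and $\lambda=1/\rho$ on the rest of $K'$. The area $A$ of the metric $\lambda|dz|$ is bounded independently of $w_0$ and $\sigma$.

Take $t\in(\eta\sigma,\sigma/4)$, omitting the finitely many values for which $\partial B(w_0,t)$ meets one of the first $n$ images of a critical point. Let $W_j=W_j(t)\ni w_j$ be the successive pullbacks of $W_0=B(w_0,t)$. Let $m=m(t)$ be the first $j\ge1$ for which $\partial W_j$ has $\lambda$-length at least $1/2$, or $m=n$ if there is no such $j<n$. By the choice of $\rho$, the sets $W_0,\dots,W_m$ are Jordan domains.

Suppose $1\le j<m$ and $\overline W_j$ meets $B(w_0,\sigma/2)$. By assumption $W_j$ does not contain this disc, so $\partial W_j$ meets it. Being short, $\partial W_j$ lies in $B(w_0,\sigma)$, and hence so does $w_j$. Thus
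$$\#\{0\le j<m:\ \overline W_j\cap B(w_0,\sigma/2)\ne\emptyset\}\le k.\tag{2.1}$$
If a point lies in $W_{j_1},\dots,W_{j_l}$ with $1\le j_1<\dots<j_l\le m$, its image under $f^{j_1}$ lies in $W_0$ and in each $W_{j_i-j_1}$. Hence $l\le k$. So every critical point is met at most $k$ times, and $f^m:W_m\to W_0$ has degree at most $D=D(k)$.

It remains to find $t$ with $m(t)=n$. If there is none, then for all $t$ the Cauchy–Schwarz inequality gives
$$\frac14\le 2\pi Dt\int_{\partial W_m}\frac{\lambda^2}{|(f^m)'|}\,|dz|.$$
Let $E_m$ be the union of the curves $\partial W_m(t)$ with $m(t)=m$. Divide by $t$ and integrate to obtain
$$\log\frac1{4\eta}\le 8\pi D\sum_m\int_{E_m}\lambda^2.$$
Suppose $z\in E_{m_1}\cap\dots\cap E_{m_l}$ with $m_1<\dots<m_l$, and $z\in\partial W_{m_l}(t)$ with $m(t)=m_l$. Then $f^{m_i}(z)\in\overline W_{m_l-m_i}(t)\cap B(w_0,\sigma/4)$, so $l\le k$ by (2.1). The sum is therefore at most $kA$, which is impossible for small $\eta$. $\square$

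Next we consider sequences, and suppress their index. Let $z\in K$, $\sigma\to0$ and $q\ge1$. Let $g_0=\mathrm{id},g_1,\dots,g_q$ be univalent on $B(z,\sigma)$, with $f\circ g_{j+1}=g_j$ and $g_j(z)\in K$. To *rescale* a map means to conjugate it by $\zeta\mapsto z+\sigma\zeta$. We assume:

(a) $\min_j|g_j'(z)|$ is bounded away from $0$, and $\sigma\max_j|g_j'(z)|\to0$.

(b) For every $R$, eventually no disc of radius at most $R\sigma$ containing $z$ is mapped into a compact subset of itself by an iterate of $f$.

(c) There is no subsequence along which the rescalings of $g_j$ and $g_{j'}$, for some $0\le j<j'<q$, have a common finite limit.

**Proposition 2.2.** *Assume (a), (b) and (c).*

*(I) Suppose $K$ contains no critical point. Then for every $R$, eventually all $g_j$ extend univalently to $B(z,R\sigma)$, and $\max_j\operatorname{diam}g_j(B(z,R\sigma))\to0$.*

*(II) Suppose the rescaled $g_q$ tend to the identity. Then the rescaled $f^q$ tend to the identity locally uniformly in $\mathbb C$.*

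*Proof.* Fix $R\ge2$ and rescale, so that $z=0$ and $\sigma=1$. We call a quantity *small* if it tends to zero in the original coordinate, uniformly in $j$.

First, the number of $j$ for which $g_j(\overline B(0,1/2))$ meets $B(0,16R)$ is bounded, say by $k_0$. Indeed, if $|g_j'(0)|\to\infty$ for such indices, then $g_j(B(0,3/4))\supset B(0,2)$ by Koebe's theorem, contrary to (b). So these $g_j$ form a normal family with finite limits, and (c) bounds their number.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $B(0,8R)$ and supported in $B(0,16R)$. Set
$$N(w)=\sum_{j=0}^q\chi(g_j(w))^2\ge1 .$$
Fix $k>k_0$. Continue the $g_j$ outwards along the radii $\{1/2\le|w|\le2R\}$, omitting the finitely many that meet one of the first $q$ images of a critical point. Stop when $N$ reaches $k$, or when some $g_j(w)$ reaches distance $\rho$ from $K$ in the original coordinate. On the set $S$ swept out before stopping, each $g_j$ is holomorphic and injective.

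If $g_{j_1}(w_1)=\dots=g_{j_l}(w_l)$ with $j_1<\dots<j_l$ and $w_i\in S$, then $g_{j_l-j_i}(w_l)=w_i$. So $N(w_l)\ge l$. Thus no point is covered more than $t$ times by the sets $g_j(S\cap\{N\le t\})$. It follows that
$$\int_{S\cap\{N\le t\}}|\nabla\sqrt N|^2\le\sum_j\int_{S\cap\{N\le t\}}|\nabla\chi|^2(g_j)\,|g_j'|^2\le t\int|\nabla\chi|^2 .$$
Summing over dyadic $t$ gives
$$\int_S|\nabla\log N|^2\le C\log k.\tag{2.2}$$
If all radii were stopped by $N=k$, the Cauchy–Schwarz inequality would give $\log^2(k/k_0)\le C(R)\log k$. So for a suitable $k=k(k_0,R)$, some radius is not stopped in this way.

Let $w$ be a point of this radius before stopping. At most $k$ of the points $g_j(w)$ lie in $B(w,6R)$. By (b), Lemma 2.1 applies. It gives a fixed $\eta_1\in(0,1/4)$ such that the pullback $W\ni g_q(w)$ of $B(w,\eta_1)$ has degree at most $D$. We claim that $g_q$, and hence every $g_j$, extends univalently to $B(w,\eta_1/2)$.

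In case (I) this is clear. In case (II) we move along the radius in steps of $\eta_1/4$, so we may assume that $g_q\to\mathrm{id}$ on a fixed disc about $w$. Let $\psi:\mathbb D\to W$ be conformal with $\psi(0)=g_q(w)$. Then $f^q\circ\psi=w+\eta_1b$, where $b$ is a Blaschke product of degree at most $D$ with $b(0)=0$. The derivative $|\psi'(0)|$ is bounded above and below. Along any subsequence we may thus pass to a univalent limit $\psi$ and a nonconstant finite Blaschke product $b$, and these satisfy $\psi=w+\eta_1b$. So $\psi(\mathbb D)=B(w,\eta_1)$, and $f^q\to\mathrm{id}$ on compact subsets of this disc. This proves the claim and allows the next step.

Koebe's theorem along the chain of discs gives $|g_j(w)-g_j(0)|\le C|g_j'(0)|$, which is small by (a). Hence our radius is not stopped at all.

Repeat the argument for the circles $|w|=t$, $R<t<2R$, each traversed once starting from this radius, with $k$ in place of $k_0$. We obtain a circle $\gamma$ along which all $g_j$ continue, with $g_j(w)-g_j(0)$ small. In case (II), moreover, $g_q\to\mathrm{id}$ near $\gamma$.

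In case (I), suppose that $g_j$ extends to the closed disc bounded by $\gamma$. Its image is small by the maximum principle, so $g_{j+1}$ extends too. Induction proves (I).

In case (II), the continuation of $g_q$ closes up, since it stays close to the identity. So $g_q(\gamma)$ is a Jordan curve close to $\gamma$. Its images under $f^j$, $j\le q$, are small and close to $K$. By induction and the maximum principle, the same holds for the images of its interior. Hence $f^q$ is holomorphic there, and $f^q\to\mathrm{id}$ by the maximum principle. $\square$

## 3. Proof of Theorem 1.2

Assume that $X$ contains no critical point. Let $A\subset\Delta$ be the open annulus between $X$ and an invariant curve. Place $\infty$ in $\Delta\setminus\overline A$ and put $K=\overline A$. Choose $\rho$ as in Section 2, so small that $f$ is univalent on each $B(z,\rho)$, $z\in K$. Fix $L\ge1$ with $1/L\le|f'|\le L$ on these discs.

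For $z\in K$ let $r_n(z)$ be the largest $r\le\rho$ such that
$$f^j(B(z,r))\subset B(f^j(z),\rho)\quad\text{for }0\le j\le n.$$
Then $f^n$ is univalent on $B(z,r_n(z))$, and $r_n(z)\ge\rho L^{-n}$. Since $X$ is disjoint from the Fatou set,
$$r_n(z)\to0\quad\text{as } n\to\infty\text{ and }\operatorname{dist}(z,X)\to0.\tag{3.1}$$
Note also that if $z\in A$ is close to $X$, then so is its whole orbit.

Call $q\ge1$ an *$\varepsilon$-return* of $z$ if
$$|f^q(z)-z|\le\varepsilon\, r_{3q}(z)\quad\text{and}\quad|(f^q)'(z)-1|\le\varepsilon .$$
By Koebe's theorem there is $\varepsilon_0>0$ such that every $\varepsilon_0$-return satisfies $|f^q-\mathrm{id}|\le r/1000$ on $B(z,r/100)$, where $r=r_{3q}(z)$.

**Lemma 3.1 (every late return has an earlier one).** *Let $\varepsilon>0$. Suppose that $z\in A$ is close enough to $X$ and that $q$ is a large enough $\varepsilon_0$-return of $z$. Put $r=r_{3q}(z)$. Then there is $0<p<q$ with $|f^p-\mathrm{id}|\le\varepsilon r$ on $B(z,r/2)$.*

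*Proof.* Take a sequence of counterexamples with $q\to\infty$ and $\operatorname{dist}(z,X)\to0$. Write $h=f^q$ and $z_j=f^j(z)$. By Koebe's theorem, $|(f^{j+q})'(z)|$ and $|(f^j)'(z)|$ differ at most by a factor $2$ for $j\le2q$.

Choose $n\in[q,2q)$ minimizing $|(f^n)'(z)|$. Set $\sigma=r|(f^n)'(z)|/4$, and on $B(z_n,\sigma)$ define
$$g_j=f^{n-j}\circ\big(f^n|_{B(z,r)}\big)^{-1},\qquad0\le j\le q.$$
Then $|g_j'(z_n)|\ge1/2$. The set $f^{n-j}(B(z,r))$ contains the disc of radius $\sigma|g_j'(z_n)|$ about $z_{n-j}$. This radius is therefore at most $r_q(z_{n-j})$, which tends to $0$ by (3.1). So (a) holds. Condition (b) holds because $z_n$ is not attracted to a cycle.

Suppose that (c) holds, and apply Proposition 2.2(I). We have $|g_q'(z_n)|\le2$ and $|g_q(z_n)-z_n|\le C\sigma$. So along a subsequence the rescaled $g_q$ converge to a univalent entire function, that is, to an affine map. Hence for every $R$ there is $R'$ such that $h$ maps $B(z_n,R\sigma)$ into $B(z_n,R'\sigma)$, with intermediate images of diameter tending to $0$. Applying this three times shows that the first $3q$ images of $B(z_n,100\sigma)$ have diameters tending to $0$.

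On the other hand, $g_{n-q}(z_n)=z_q$ and $\sigma|g_{n-q}'(z_n)|\ge r/8$. So $g_{n-q}(B(z_n,100\sigma))\supset B(z,2r)$. Together these facts give $r_{3q}(z)\ge2r$, a contradiction.

Thus (c) fails. Along a subsequence there are $n-q<j<j'\le n$ such that $f^j$ and $f^{j'}$, suitably rescaled, have the same univalent limit near $z$. By Vitali's theorem this holds on all of $B(z,r)$. Hence $T=(f^j)^{-1}\circ f^{j'}$ satisfies $|T-\mathrm{id}|=o(r)$ on $B(z,r/2)$.

Put $p=j'-j$, and let $l\le j$ be minimal with $f^{l+p}=f^l\circ T$. Suppose $l\ge1$. Composing with $f^{q-1}$ gives, near $z$,
$$f^{l-1+p}\circ h=f^{l-1}\circ h\circ T.\tag{3.2}$$
Applying $f$ yields $f^l\circ T\circ h=f^l\circ h\circ T$. Since $f^l$ is univalent, $T$ and $h$ commute. Now (3.2) gives $f^{l-1+p}=f^{l-1}\circ T$, contrary to minimality. So $l=0$ and $f^p=T$. The sequence did not consist of counterexamples. $\square$

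**Proposition 3.2.** *Let $\delta>0$ and $x\in X$. For every sufficiently small $s$ there is $p\ge1$ with $r_p(x)\ge s$ and $|f^p-\mathrm{id}|\le\delta s$ on $B(x,s)$.*

*Proof.* Fix $\varepsilon<\varepsilon_0$ and a small $S>0$. Let $z\in A$ be close to $x$, and let $q$ be its least $\varepsilon$-return with $|f^q(z)-z|\le\varepsilon S$. Such returns exist because $f$ is a rotation on $\Delta$.

If $r_{3q}(z)<S$, then $q$ is large, as $r_{3q}(z)\ge\rho L^{-3q}$. Lemma 3.1, applied with $\varepsilon/2$, then gives a smaller return of the same kind. Hence $r_{3q}(z)\ge S$.

By (3.1), $q$ stays bounded as $z\to x$. In the limit we obtain $p$ with
$$r_p(x)\ge S/2,\qquad|f^p(x)-x|\le\varepsilon S,\qquad|(f^p)'(x)-1|\le\varepsilon.$$
By Koebe's theorem, $|f^p-\mathrm{id}|\le\varepsilon S+(\varepsilon+C\tau)\tau S$ on $B(x,\tau S)$ for $\tau<1/4$. Choose $\tau$ small compared with $\delta$, then $\varepsilon$ small compared with $\tau\delta$, and put $s=\tau S$. $\square$

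*Proof of Theorem 1.2(1).* Let $a,b\in X$ with $f(a)=f(b)=w$. Apply Proposition 3.2 at $a$ and at $b$, with the same small $s$ and with $\delta<1/(2L^2)$. Call the resulting times $p$ and $p'$.

We have $|f^{p'}(w)-w|\le L\delta s$. So $f^{p'}(w)=f(a')$ for some $a'\in B(a,s)$, and
$$f^{p+p'}(a)=f^{p-1}(f^{p'}(w))=f^p(a')\in B(a,2s).$$
In the same way $f^{p+p'}(b)\in B(b,2s)$. These two points are equal, so $|a-b|\le4s$. Letting $s\to0$ gives $a=b$. $\square$

*Proof of Theorem 1.2(2).* Suppose that $\alpha\in\mathcal H$ and that $X$ contains no critical point. By (1), $f$ is injective on $\overline A$, and hence on a smoothly bounded closed connected neighborhood $V$ of $\overline A$. Extend $f|_V$ to a diffeomorphism $\tilde f$ of the sphere.

For each invariant curve $\gamma_t\subset A$, let $U_t$ be the side of $\gamma_t$ that contains $X$. As $\gamma_t$ approaches $X$, the interior of $\bigcap U_t$ consists of simply connected components $W$ with $\partial W\subset X$. They are permuted by $\tilde f$. All but finitely many lie in $V$, since each of the others contains a disc of fixed radius.

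Every $W$ is periodic. To see this, take a disc in $W$ whose boundary touches $X$ at a point $x$. Apply Proposition 3.2 at $x$, with $\rho$ so small that $V$ contains the $\rho$-neighborhood of $K$. It gives an iterate that maps a point of this disc into the disc.

Let $k$ be the period of $W$, and fix $w_0\in W$. The normalized Riemann maps $\psi_t:(\mathbb D,0)\to(U_t,w_0)$ converge to a Riemann map $\psi$ of $W$. The maps $H_t=\psi_t^{-1}\tilde f^k\psi_t$ are uniformly quasiconformal, and $H_t(0)$ converges in $\mathbb D$. So they converge uniformly on $\overline{\mathbb D}$ to $H=\psi^{-1}\tilde f^k\psi$. By continuity of the rotation number, $H|_{\partial\mathbb D}$ has rotation number $\pm k\alpha$.

If $k>1$, the points $a_t=\psi_t^{-1}(\tilde f(w_0))$ tend to $\partial\mathbb D$. The hyperbolic distance from $a_t$ to $H_t(a_t)$ is at most the corresponding distance in $\tilde f(W)$, so it is bounded. Then $H$ has a fixed point on $\partial\mathbb D$, which is impossible. Hence $k=1$.

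Near $\partial\mathbb D$ the map $H$ is holomorphic, so by reflection it is an analytic circle diffeomorphism. Since $\alpha\in\mathcal H$, it is analytically linearizable. So $W$ contains invariant Jordan curves, each of which bounds, together with $\partial W$, an invariant collar in $V$.

Choose one such curve in every $W\not\subset V$, and remove from $U_t$ the closed discs that these curves bound in the respective components. What remains is an $f$-invariant open subset of $V$ containing $X$. Thus $X$ lies in the Fatou set, a contradiction. $\square$

## 4. On rotation numbers outside $\mathcal H$

Let $f$ be rational and $\alpha\notin\mathcal H$. We show that $X$ contains no critical point, which completes the proof of Theorem 1.1.

It suffices to treat Siegel discs. Indeed, one can cut a Herman ring along an invariant curve and glue in a rotation on the side not containing $X$. This surgery of Shishikura [S] gives a rational map with a Siegel disc of rotation number $\pm\alpha$, topologically conjugate to $f$ near $X$.

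Let $\alpha_0=\{\alpha\}$, $\alpha_{n+1}=\{1/\alpha_n\}$ and $\beta_n=\alpha_0\cdots\alpha_n$, and let $p_n/q_n$ be the convergents of $\alpha$. We use the standard facts
$$|q_n\alpha-p_n|=\beta_n,\qquad\tfrac12<q_{n+1}\beta_n<1,\qquad\alpha_n\alpha_{n+1}\le\tfrac12,$$
and $\operatorname{dist}(p\alpha,\mathbb Z)\ge\beta_{n-1}$ for $0<p<q_n$.

Normalize so that $0$ is the center of $\Delta$ and $\infty$ is another preimage of $0$. For large $n$ write $q=q_n$, $h=f^q$, and define the upper semicontinuous function
$$\kappa(z)=\kappa_n(z)=\inf_{r>0}\ \frac1r\sup_{B(z,r)}|h-\mathrm{id}|.$$
It tends to $0$ locally uniformly on $\Delta$ as $n\to\infty$. If $|h-\mathrm{id}|\le sr$ on $B(z,r)$ with $s\le1/10$, then $|h'(z)-1|\le s$. Moreover, $\kappa\le2s$ on $B(z,r/2)$ and $h$ is univalent there.

The set $G=\{\kappa<1/10\}$ has three properties.

- The map $h$ is injective on $G$. Two points with the same image both lie in the larger of their two half-discs.
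- It lies in a disc $B(0,R_0)$ independent of $n$, because $h$ maps a fixed neighborhood of $\infty$ into $\Delta$.
- No $f^j$ with $j\le q$ has a pole in $G$. A pole of $f^j$ with $j<q$ would be a second zero of $h$.

Where $\kappa$ is small, $h$ has a unique inverse with values in $G$, and we put $f^{-j}=f^{q-j}\circ h^{-1}$. Since $f^j$ commutes with $h$, Koebe's theorem gives absolute constants $\varepsilon>0$ and $C_1\ge1$ with
$$\kappa\circ f^j\le C_1\kappa<1/10\quad\text{on }\{\kappa<10\varepsilon\},\qquad|j|\le q.\tag{4.1}$$

Let $D_y=\{|w|<e^{-2\pi y}\}$. We also regard a function on $D_y$ as a periodic function of $\zeta$ on $\{\operatorname{Im}\zeta>y\}$, where $w=e^{2\pi i\zeta}$, and we differentiate with respect to $\zeta$. The constants $c,C$ below do not depend on $n$.

**Proposition 4.1.** *There are $c,s_0>0$ such that for every large $n$ there is a locally univalent map $\Psi=\Psi_n:D_{-100/q}\to\mathbb C$ fixing $0$, with $|h'-1|\le\varepsilon$ on its image, and with the following properties.*

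*(i) For $\operatorname{Im}\zeta\ge0$, $\Psi$ is univalent on $B(\zeta,100/q)$ and on $B(\zeta,c\min(\operatorname{Im}\zeta,1))$.*

*(ii) For $|j|\le q$ and $\operatorname{Im}\zeta>-90/q$ we have $f^j\circ\Psi=\Psi\circ F_j$, where $F_j$ is univalent and $|F_j(\zeta)-\zeta-j\alpha|\le1/(5q)$.*

*(iii) Let $\Phi$ be holomorphic on some $D_y$, fix $0$, and satisfy $\kappa\circ\Phi\le s\le s_0$. Then $\Phi=\Psi\circ\chi$, where $\chi$ fixes $0$ and maps $D_y$ into $D_{c\log(1/s)/q}$.*

*Proof.* **Step 1: a domain.** Let $U_0$ be the component of $\{\kappa<\varepsilon\}$ containing $0$. Let $U$ be the union of $U_0$ and those components of its complement that lie in $\{\kappa<10\varepsilon\}$. Then $U$ is a domain with $\partial U\subset\partial U_0$. We have $\kappa\ge\varepsilon$ on $\partial U$, and $|h'-1|\le\varepsilon$ on $U$ by the maximum principle.

We claim that for a large fixed $M$, no annulus $\{t<|z-a|<Mt\}\subset U$ surrounds a point outside $U$. Given such an annulus, let $\gamma$ be its core circle, of radius $R=t\sqrt M$. The maps $f^j$, $0\le j\le q$, are univalent on the annulus with values in $B(0,R_0)$. So the curves $f^j(\gamma)$ have uniformly small diameter. By induction and the maximum principle, the $f^j$ have no poles in $B(a,R)$. Hence $|h'-1|\le\varepsilon$ there.

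Pick $z\in U_0\cap B(a,2t)$ and $r$ with $|h-\mathrm{id}|<\varepsilon r$ on $B(z,r)$. If $r\ge R/2$, then $\kappa\le2\varepsilon$ on $\overline B(a,t)$. Otherwise $|h-\mathrm{id}|\le3\varepsilon R$ on $B(a,R)$, and $\kappa\le6\varepsilon$ on $\overline B(a,t)$. In both cases $\overline B(a,t)\subset U$, which proves the claim.

Thus the complement of $U$ is uniformly perfect, with a constant independent of $n$. By Pommerenke's theorem [Po], a universal covering $\pi:(\mathbb D,0)\to(U,0)$ is then univalent on all hyperbolic discs of some fixed radius. In particular the hyperbolic density of $U$ is comparable to $1/\operatorname{dist}(\cdot,\partial U)$.

**Step 2: the chart.** Let $m\ge0$ be minimal with $\kappa\circ\pi<\varepsilon/C_1$ on $D_m$. By (4.1), the maps $f^j\circ\pi$, $|j|\le q$, lift to maps $\tilde F_j:(D_m,0)\to(\mathbb D,0)$. Schwarz's lemma gives $|\tilde F_j(w)|\le e^{2\pi m}|w|$, and so $\tilde F_{-j}\circ\tilde F_j=\mathrm{id}$ on $D_{2m}$. Hence for $\operatorname{Im}\zeta>2m$,
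$$\tilde F_j(\zeta)=\zeta+j\alpha+u_j(\zeta),\qquad|\operatorname{Im}u_j|\le m,$$
with $u_j$ periodic and vanishing at $i\infty$.

Fix a small $\delta>0$. There is $L=L(\delta)$ such that $|u_j'|\le\delta$ for $\operatorname{Im}\zeta>Lm$. On this half-plane the average
$$\Lambda(\zeta)=\frac1q\sum_{j=0}^{q-1}\big(\tilde F_j(\zeta)-j\alpha\big)$$
is univalent, with $|\Lambda'-1|\le\delta$ and $|\operatorname{Im}(\Lambda-\mathrm{id})|\le m$. Put $F_j=\Lambda\tilde F_j\Lambda^{-1}$ and $u=u_q\circ\Lambda^{-1}$. Then $|u'|\le2\delta$ and $F_1(\eta)=\eta+\alpha+u(\eta)/q$.

Consider a horizontal line of height greater than $(L+10)m$, and let $W$ be the maximum of $|u|$ on it. For $\eta$ on this line,
$$F_j(\eta)-\eta-j\alpha=\frac1q\sum_{l<j}u(F_l(\eta)),\qquad0\le j\le q.\tag{4.2}$$
The maximal modulus $e$ of the left side satisfies $e\le W+2\delta e$, so $e\le2W$.

The mean of $u$ on the line is zero, and the points $l\alpha$, $l<q$, are within $1/q$ of equally spaced points modulo $1$. So for $j=q$ the right side of (4.2) is $O(\delta(W+1/q))$. The left side equals $u(\eta)+O(\delta(W+1/q))$, because $|\Lambda'-1|\le\delta$ and $|q\alpha-p_n|<1/q$. Therefore $W\le C\delta(W+1/q)$. For small $\delta$ this gives $e\le1/(5q)$. The same bound follows for the inverses $F_{-j}$.

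Put $y_0=L_1(m+1/q)$ with a large constant $L_1$, and $\Psi(\zeta)=\pi(\Lambda^{-1}(\zeta+iy_0))$. Conjugate the $F_j$ by the same translation. Then (i) and (ii) hold, and Koebe's theorem gives
$$|h\circ\Psi-\Psi|\le C|\Psi'|/q\qquad\text{for }\operatorname{Im}\zeta\ge-50/q.\tag{4.3}$$

**Step 3: $m\le C/q$.** The numbers $m$ are bounded, since $|\pi(w)|\le R_0|w|$ and $\kappa\to0$ near $0$. Suppose $qm\to\infty$ along a subsequence. Choose $w_0\in\partial D_m$ with $\kappa(\pi(w_0))\ge\varepsilon/C_1$, and let $d=\operatorname{dist}(\pi(w_0),\partial U)$.

Precompose with automorphisms of $\mathbb D$ taking $0$ to $w_0$. By Step 1, the maps $(\pi-\pi(w_0))/d$ then form a normal family with nonconstant limits. The functions $(h\circ\pi-\pi)/d$ have locally bounded derivatives, as $|h'-1|\le\varepsilon$ on $U$. By (4.3) they are $O(1/(qm))$ on a hyperbolic disc of fixed radius at bounded distance from $w_0$, namely at height about $2y_0$. So they tend to zero everywhere. Hence $\kappa(\pi(w_0))\to0$, a contradiction.

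It follows that $y_0\le C/q$, and so
$$\operatorname{dist}(\Psi(\zeta),\partial U)\le C|\Psi'(\zeta)|\,e^{Cq\operatorname{Im}\zeta}/q\qquad\text{for }\operatorname{Im}\zeta\ge0.\tag{4.4}$$

**Step 4: $h$ is not too close to the identity.** For $1\le p\le q$ put
$$v_p=\frac{f^p\circ\Psi-\Psi}{\Psi'},\qquad M_p(y)=\max_{\operatorname{Im}\zeta=y}|v_p(\zeta)|.$$
The function $v_p$ is periodic and holomorphic, with value $(e^{2\pi ip\alpha}-1)/(2\pi i)$ at $i\infty$. By the maximum principle,
$$M_p(0)\ge c/q\qquad\text{for }0<p<q.\tag{4.5}$$
If $\operatorname{Im}\zeta_1=y\ge0$, the sets $F_j(B(\zeta_1,3/q))$, $0\le j<q$, cover the line of height $y$ modulo $1$. Since $f^j$ commutes with $f^p$, Koebe's theorem shows that for $s\le1$,
$$|v_p|\le s/q\ \text{ on }B(\zeta_1,3/q)\quad\Longrightarrow\quad M_p(y)\le Cs/q.\tag{4.6}$$

These two estimates exclude the following situation:

$(*)$ Along a subsequence there are $0<p<q$, a real $\zeta_1$, and a disc in $\Psi(B(\zeta_1,20/q))$ of radius $r\ge c|\Psi'(\zeta_1)|/q$, on which $|f^p-\mathrm{id}|=o(r)$.

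Indeed, $f^p\circ\Psi$ is univalent on $B(\zeta_1,50/q)$. So in this situation Vitali's theorem gives $qv_p\to0$ on $B(\zeta_1,3/q)$, contrary to (4.5) and (4.6).

We claim that $M_q(0)\ge c/q$ too. Suppose that $qM_q(0)\to0$ along a subsequence. By (4.3) and the three lines theorem, $qv_q\to0$ uniformly for $\operatorname{Im}\zeta\ge-20/q$. Let $\zeta_0$ minimize $|\Psi'|$ on $\mathbb R$, and put
$$z=\Psi(\zeta_0),\qquad\sigma=|\Psi'(\zeta_0)|/q,\qquad g_j=f^{-j}\ \text{ on }B(z,\sigma).$$
We check the assumptions of Proposition 2.2(II), with $K=\{|z|\le R_0,\ |f(z)|\le R_0\}$. The rescaled $g_q$ tend to the identity.

By (ii), $|g_j'(z)|$ is comparable to $|\Psi'(\zeta_0-j\alpha)|/|\Psi'(\zeta_0)|\ge1$. Also $\max_{\mathbb R}|\Psi'|/q\to0$. Otherwise, along a subsequence, a fixed disc would lie in some $\Psi(B(\zeta_1,1/q))$ with $\zeta_1$ real, and $f^{q_n}\to\mathrm{id}$ on it. Taking for $p$ the preceding $q_{n'}$ of this subsequence would give $(*)$. So (a) holds.

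Condition (b) holds because $f$ has finitely many attracting periodic points, and $h'\to0$ near them, whereas $|h'(z)-1|\le\varepsilon$. Finally, if the rescaled $g_j$ and $g_{j'}$ had a common limit, then $p=j'-j$ would give $(*)$. So (c) holds.

By Proposition 2.2(II), $\kappa\to0$ uniformly on $B(z,R\sigma)$ for every $R$. But by (4.4), $B(z,C\sigma)$ meets $\partial U$, where $\kappa\ge\varepsilon$. This proves the claim.

The function $\log M_q$ is convex, and $M_q(-1/q)\le C/q$. Hence
$$M_q(y)\ge c\,e^{-Cqy}/q\qquad\text{for }y\ge0.\tag{4.7}$$

**Step 5: proof of (iii).** For $s<\varepsilon$ the map $\Phi$ has values in $U$, so it lifts through $\pi$. Suppose that the lift, read in the coordinate of $\Psi$, leaves $D_{y_1}$ for some $y_1\ge0$. Then there is a curve from a point $\zeta_1$ of height $y_1$ to $\partial B(\zeta_1,1/q)$, lying above height $y_1$, along which $\kappa\circ\Psi\le s$.

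If $s<\varepsilon/4$ and $\kappa(z)\le s$, then $|h-\mathrm{id}|\le2sr$ on some disc $B(z,r)$ whose half-disc lies in $U$. So $|h(z)-z|\le4s\operatorname{dist}(z,\partial U)$. By (4.4), $q|v_q|\le Cse^{Cqy_1}$ on the curve.

By (4.3) and the two constants theorem, $q|v_q|\le C(se^{Cqy_1})^b$ on $B(\zeta_1,3/q)$, with an absolute constant $b>0$. Now (4.6) and (4.7) give $qy_1\ge c\log(1/s)-C$. This proves (iii), after decreasing $c$ and choosing $s_0$ small. $\square$

We now recall Yoccoz's description of $\mathcal H$ [Y]. Let
$$\mathcal B_n=\sum_{j\ge n}\frac{\beta_{j-1}}{\beta_{n-1}}\log\frac1{\alpha_j},\qquad\beta_{-1}=1.$$
Given $n_0\ge0$, define $x_{n_0}=0$ and
$$x_{n+1}=\begin{cases}e^{x_n}&\text{if }x_n\le\log(1/\alpha_n),\\[2pt]\big(x_n-\log(1/\alpha_n)+1\big)/\alpha_n&\text{otherwise.}\end{cases}$$
Then $\alpha\in\mathcal H$ if and only if $\mathcal B_0<\infty$ and for every $n_0$ there is $n\ge n_0$ with $x_n\ge\mathcal B_n$. Directly from the definition,
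$$x_{n+1}\ge x_n+1,\qquad x_n\le\alpha_nx_{n+1}+\log\min(x_{n+1},1/\alpha_n).\tag{4.8}$$

Since $\alpha\notin\mathcal H$, we can choose $n_0$ so that
$$\liminf_{n\to\infty}\beta_{n-1}x_n=0.\tag{4.9}$$
Indeed, if $\mathcal B_0<\infty$, choose $n_0$ with $x_n<\mathcal B_n$ for all $n\ge n_0$, and use $\beta_{n-1}\mathcal B_n\to0$. If $\mathcal B_0=\infty$, the second formula for $x_{n+1}$ cannot apply for all large $n$, since $\beta_{n-1}x_n$ would tend to $-\infty$. Whenever the first formula applies, $\beta_nx_{n+1}\le\beta_{n-1}$.

*End of the proof of Theorem 1.1.* Let $\varphi:\mathbb D\to\Delta$ be a linearizing map, and fix $t>0$. Let $y_n$ be the supremum of the $y\ge0$ such that $\varphi|_{D_t}=\Psi_n\circ\chi$ with $\chi(0)=0$ and $\chi(D_t)\subset D_y$. Put $Y_n=y_n/\beta_{n-1}$.

For large $N$ we have $\kappa_N\le s_0$ on $\varphi(D_{t/2})$. So Proposition 4.1(iii) and Schwarz's lemma give
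$$Y_N\ge\frac{t}{2\beta_{N-1}}.\tag{4.10}$$

Next we compare consecutive levels. Let $Y_*$ be a large constant, let $n$ be large, and suppose $Y_{n+1}\ge Y_*$. Put
$$Y'=\min\big(Y_{n+1},\max(1/\alpha_n,Y_*)\big),\qquad y=Y'\beta_n .$$
Then $y\le y_{n+1}$ and $y\le Y_*\beta_{n-1}\le1$. By Proposition 4.1(ii), in the chart $\Psi_{n+1}$ the map $f^{q_n}$ moves points by at most $2/q_{n+1}$ modulo $1$. By (i) and Koebe's theorem,
$$\kappa_n\circ\Psi_{n+1}\le C/Y'\le s_0\qquad\text{on }D_y.$$
Now (iii) and Schwarz's lemma give $y_n\ge y_{n+1}-y+c\log(Y'/C)/q_n$. Dividing by $\beta_{n-1}$, we obtain constants $c\in(0,1]$ and $C$, independent of $t$, such that
$$Y_{n+1}\ge Y_*\quad\Longrightarrow\quad Y_n\ge\alpha_nY_{n+1}+c\log\min(Y_{n+1},1/\alpha_n)-C.\tag{4.11}$$

Put $C'=C+c\log(2/c)$. Choose $n_1$, independently of $t$, so large that for all $n\ge n_1$ the implication (4.11) holds and $cx_n/2\ge\max(4C',Y_*)$. By (4.9) and (4.10) there is $N>n_1$ with $Y_N\ge cx_N$.

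Set $e_N=0$ and $e_n=\alpha_ne_{n+1}+C'$, so that $e_n\le4C'$. We claim that $Y_n\ge cx_n-e_n$ for $n_1\le n\le N$. If this holds for $n+1$, then $Y_{n+1}\ge cx_{n+1}/2\ge Y_*$. So (4.11) and (4.8) give
$$Y_n\ge c\,\alpha_nx_{n+1}+c\log\min(x_{n+1},1/\alpha_n)-\alpha_ne_{n+1}-C'\ge cx_n-e_n .$$

In particular $\varphi(D_t)$ lies in the image of $\Psi_{n_1}$, for every $t>0$. Hence $|(f^{q_{n_1}})'-1|\le\varepsilon$ on $\Delta$, and by continuity on $\partial\Delta$. So $\partial\Delta$ contains no critical point. $\square$
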